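\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\fp}{\mathfrak{p}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
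\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{A trace formula for pure spinors: the elliptic terms,\\ and the $5$- and $7$-torsion of class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be $5$ or $7$, and let $F$ be a number field containing the $(p-1)$-th roots of unity. The group $\Sp(p-1)$ acts on the cone of pure spinors of a $2p$-dimensional quadratic space, with generic stabilizer of order $p$. We prove that the elliptic part of the corresponding trace formula is asymptotic to its stable counterpart. We deduce the average size of the Selmer groups of the twists of any Galois module of order $p$. In particular, when the fields $F(m^{1/(p-1)})$ are ordered by the height of $m$, each faithful eigenspace in the $p$-torsion of the class group has mean order $1+p^{-[F:\Q]/2}$. This is the value predicted by Cohen and Martinet.
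\end{abstract}

\begin{flushleft}
\small MSC classification (2020): \textbf{11R29}, 11F72, 11R45, 11G05.
\end{flushleft}

\tableofcontents

\section{Introduction}
Let $F$ be a number field, $\A$ its ring of ad\`eles, and $G$ a reductive $F$-group acting on a variety $X$. Integrating $\sum_{x\in X(F)}\Phi(g^{-1}x)$ over $G(F)\backslash G(\A)$ yields, at least formally, a sum of orbital integrals indexed by rational orbits. For the conjugation action on $X=G$, this is the geometric side of the Arthur--Selberg trace formula. To \emph{stabilize} such a sum is to compare it with a sum indexed by geometric orbits. The discrepancy is measured by the Galois cohomology of the stabilizers.

For the elliptic terms of $X=G$, the comparison is due to Langlands \cite{Lan83} and Kottwitz \cite{Ko86}. W.-W.~Li carried it out for the metaplectic cover of the symplectic group \cite{Li15}, and later for its whole trace formula \cite{Li21}. In \cite{Li15}, the characters $\kappa$ responsible for instability form groups $\{\pm1\}^I$ indexed by quadratic extensions, so their arithmetic is that of genus theory.

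One can also use this method in the opposite direction. If the elliptic terms can be evaluated independently, then stabilization computes the cohomology of the stabilizers on average. We do this for two actions of the symplectic group in which that cohomology is the $5$-torsion and the $7$-torsion of class groups. From \cite{Li15} we keep the group and the plan of the argument. Covering groups play no role below.

The heuristics of Cohen, Lenstra and Martinet \cite{CL84,CM90} predict the mean size of the $p$-torsion of class groups, for $p$ prime to the order of the Galois group. Over number fields, the known cases concern $p=2$ and $p=3$. They include the $3$-torsion of quadratic extensions \cite{DH71,DW88} and of other $2$-extensions \cite{LWW}, and the $2$-torsion of cubic fields \cite{Bh05}. Much more is known over function fields \cite{EVW}, and for primes dividing the degree \cite{Sm}. To our knowledge, no such mean value over a number field was known for any $p\geq5$.

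Throughout this article,
\[ p\in\{5,7\},\qquad d=p-1,\qquad F\supset\mu_d . \]
Fix one of the two isomorphisms $\iota:\mu_d\to\F_p^\times$. A class $m\in F^\times/F^{\times d}$ has a Kummer character and a height:
\[ \chi_m(\sigma)=\iota\bigl(\sigma(m^{1/d})/m^{1/d}\bigr),\qquad \hgt(m)=\prod_{v<\infty}q_v^{[v(m)]}, \]
where $[k]\in\{0,\dots,d-1\}$ is the residue of $k$ modulo $d$. Every Galois character with values in $\F_p^\times$ is some $\chi_m$. Our main result (Theorem \ref{thm:selmer}) is
\[ \operatorname*{Average}_{m}\ |\Sel(M\otimes\chi_m)|=1+\prod_{v\in S}\frac{|\mathcal L_v|}{|H^0(F_v,M\otimes\chi_{m_v})|}, \]
where
\begin{itemize}
\item $M$ is any Galois module of order $p$, and $S$ is any finite set of places containing the archimedean ones;
\item $m$ runs, in order of height, over the classes with prescribed localizations $m_v$ for $v\in S$;
\item the Selmer group consists of the cohomology classes that are unramified outside $S$ and lie in a prescribed subgroup $\mathcal L_v$ at each $v\in S$.
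\end{itemize}

Here are two consequences (Corollaries \ref{cor:class} and \ref{cor:curves}).
\begin{enumerate}
\item The $\chi_m$-eigenspace in $\Cl(F(m^{1/d}))[p]$ has mean order $1+p^{-[F:\Q]/2}$. Thus the mean is $6/5$ for the $5$-torsion of $\Q(i,m^{1/4})$, over fourth-power-free Gaussian integers $m$ ordered by norm. It is $8/7$ for the $7$-torsion of $\Q(\sqrt{-3},m^{1/6})$, over sixth-power-free Eisenstein integers.
\item Consider the curves $y^2=x^3+mx$ if $p=5$, and $y^2=x^3+m$ if $p=7$. The Selmer group of an endomorphism of degree $p$ has mean order $2$. At least $3/4$, respectively $5/6$, of these curves have rank zero over $F$.
\end{enumerate}
The ordering matters to our method. We do not treat the ordering by discriminant, and for squarefree $m$ we obtain the predicted value only as an upper bound. For $p=3$, a formula of the same shape was obtained for isogenies in \cite{BKLS}. For quartic twists over $\Q(i)$, an approach to ranks through $L$-functions is given in \cite{CFD}.

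The group is $G=\Sp(d)$, and $X$ is the cone of pure spinors of a quadratic space of dimension $2p$. It plays the part that binary cubic forms play for $p=3$. There is one invariant $\Delta$, of degree $2d$, and the stabilizers along the fibre $\Delta=m$ are $\mu_p\otimes\chi_m$. The proof has two parts.
\begin{enumerate}
\item \emph{Orbital integrals.} Rational orbits are parametrized by $H^1(F,\mu_p\otimes\chi_m)$. An unramified computation then turns the elliptic part $T_\el$ of the trace formula into a sum of orders of Selmer groups.
\item \emph{Evaluation.} The cone is homogeneous under the larger group $\mathrm{Spin}(2p)$, so its rational points equidistribute. To integrate this statement over $G(F)\backslash G(\A)$, we must control the cusp. We must also sieve out the singular locus of $\Delta$.
\end{enumerate}
The outcome is that $T_\el$ is asymptotic to the stable distribution $ST$ (Theorem \ref{thm:main}).

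Several ideas come from elsewhere. The two actions are among those studied by Rizzoli \cite{Ri} in his work on generic stabilizers; we give independent proofs of what we need. We were led to them by the finite-dimensional Nichols algebras attached to the affine groups of $\F_5$ and $\F_7$ \cite{AG03}, and by the link between Nichols algebras and counting field extensions \cite{ETW}. Orbits on a quadric were counted in \cite{ABS}. Our inequality in the cusp adapts the tangent space argument of Belkale and Kumar \cite{BK06}. The sieve is a version of Ekedahl's \cite{Ek91}, which was extended to quadrics in \cite{BH21}.

\subsection*{Organization of this article}
In \S\ref{sec:spinors} we describe the action and its orbits. Measures, orbital integrals and heights are set up in \S\ref{sec:measures}. Three counting theorems are stated in \S\ref{sec:statements}. Granting them, we prove the main results in \S\ref{sec:stab}. The counting theorems are proved in \S\S\ref{sec:equi}--\ref{sec:sieve}.

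\subsection*{Conventions}
\paragraph*{Fields.} All archimedean places of $F$ are complex. Its ring of integers is $\OO$. At a finite place $v$, the residue field $k_v$ has order $q_v$ and characteristic $\ell_v$. Absolute values are normalized by the product formula. A real number $t>0$ is viewed as an id\`ele through the diagonal of $F_\infty^\times$, so $|t|=t^{[F:\Q]}$.

\paragraph*{Cohomology.} For a finite Galois module $M$ over a non-archimedean field $F_v$, the unramified subgroup $H^1_\ur(F_v,M)$ has order $|H^0(F_v,M)|$. If $\ell_v$ is prime to $|M|$, its index in $H^1$ is $|H^0(F_v,M^\vee)|$, where $M^\vee$ is the Cartier dual.

\paragraph*{Measures.} Adelic groups carry Tamagawa measures, and $[G]=G(F)\backslash G(\A)$. The Tamagawa numbers of split simply connected groups and of unipotent groups are $1$. A \emph{Riemann function} is a bounded measurable function of compact support that is continuous almost everywhere.

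\section{Pure spinors}\label{sec:spinors}
\subsection{The groups}
Let $W$ be a symplectic $F$-space with basis $(e_a)_{a\in\F_p^\times}$, in which $e_a$ pairs only with $e_{-a}$. Put $G=\Sp(W)$. Its diagonal torus $T$ acts on $e_a$ by a character $\epsilon_a$, and $\epsilon_{-a}=-\epsilon_a$. Embed $A=\mu_p$ in $T$ by $\zeta e_a=\zeta^ae_a$. Then
\[ Z_G(A)=T,\qquad N_G(A)/T=\mathrm{Aut}(A)=\F_p^\times . \]
Put
\[ V=\mathrm{Sym}^2W\quad(p=5),\qquad V=\ker\bigl(\textstyle\bigwedge^2W\to F\bigr)\quad(p=7). \]
This is an orthogonal representation of dimension $2p$. Under $A$ it splits into planes $V_c$, $c\in\F_p$, with $V_c$ dual to $V_{-c}$. The weights of $T$ on the planes with $c\neq0$ are given, up to this duality, by the following table.
\[
\begin{array}{c|c|c|c}
p&c&\text{weights on }V_c&\text{difference }\delta_c\\ \hline
5&2&2\epsilon_1,\ -\epsilon_1-\epsilon_2&3\epsilon_1+\epsilon_2\\
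5&4&2\epsilon_2,\ \epsilon_1-\epsilon_2&-\epsilon_1+3\epsilon_2\\ \hline
7&1&\epsilon_2-\epsilon_1,\ -\epsilon_2-\epsilon_4&-\epsilon_1+2\epsilon_2+\epsilon_4\\
7&2&\epsilon_4-\epsilon_2,\ -\epsilon_4-\epsilon_1&\epsilon_1-\epsilon_2+2\epsilon_4\\
7&4&\epsilon_1-\epsilon_4,\ -\epsilon_1-\epsilon_2&2\epsilon_1+\epsilon_2-\epsilon_4
\end{array}
\]
The determinant of the $\delta_c$ is $10$, respectively $14$. Hence they define an isogeny $T\to\Gm^{d/2}$ with kernel $\pm A$.

The plane $V_0$ is fixed by $T$. If $p=5$, it is the Lie algebra of $T$. If $p=7$, it is the sum-zero plane in the permutation representation on $\F_7^\times/\pm1$. A generator of $N_G(A)/T$ therefore acts on $V_0$ with eigenvalues $\xi^{\pm1}$, where $\xi$ has order $4$, respectively $3$. In both cases
\begin{equation}\label{eq:xi}
-\xi\ \text{ is a primitive $d$-th root of unity.}
\end{equation}
The two eigenlines are isotropic and defined over $F$, so $V$ is split. Let $L_0$ be the eigenline for $\xi$.

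Let $\mathcal Y$ be the variety of Lagrangian subspaces $L=L_0\oplus\bigoplus_{c\ne0}L_c$ of $V$, where each $L_c\subset V_c$ is a line not stable under $T$. The lines $L_c$ for the values of $c$ in the table can be chosen freely, and they determine the others. Thus $\mathcal Y$ is a single $T$-orbit with stabilizer $\pm A$. It is stable under $N_G(A)$.

Put $H=\mathrm{Spin}(V)$. Since $G$ is simply connected, it maps to $H$. Let $\bar X$ be the component of the variety of Lagrangians that contains $\mathcal Y$. Then
\[ \dim\bar X=pd/2=\dim G . \]
We recall some standard facts \cite{Ch}. The Picard group of $\bar X$ is generated by the bundle $\OO(1)$ of the half-spin embedding. Let $X$ be the cone over $\bar X$ with its vertex removed. Its points are the \emph{pure spinors}, and we write $L_x$ for the Lagrangian of $x\in X$. The square of the line spanned by $x$ is equivariantly $\det L_x$. The tangent space of $\bar X$ at $L$ is $\bigwedge^2L^*$, so $\det T\bar X=\OO(2d)$.

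The determinant of the infinitesimal action $\mathfrak g\to T_L\bar X$ is therefore a $G$-invariant function
\[ \Delta:X\to\mathbb A^1,\qquad\text{homogeneous of degree }2d . \]
Write $X_m=\Delta^{-1}(m)$ and $X_\reg=\{\Delta\ne0\}$. Let $\Gamma_x\subset G$ be the stabilizer of $L_x$. It acts on $x$ by a character $\theta_x$, whose kernel is the stabilizer $G_x$.

\subsection{The generic stabilizer}
Fix $x_0\in X(F)$ with $L_{x_0}\in\mathcal Y$. Write $\Gamma$ and $\theta$ for $\Gamma_{x_0}$ and $\theta_{x_0}$.

\begin{proposition}\label{prop:stab}
Over $\bar F$ we have $G_{x_0}=A$ and $\Gamma=A\rtimes\langle n\rangle$. The character $\theta$ maps $\langle n\rangle$ isomorphically onto $\mu_{2d}$, and $n$ acts on $A$ by a generator of $\F_p^\times$. The group $\Gamma$ acts irreducibly on $W$.
\end{proposition}
\begin{proof}
Put $\Gamma'=\Gamma\cap N_G(A)$. Since $T$ is transitive on $\mathcal Y$, this is an extension of $\F_p^\times$ by $\pm A$. Choose $n\in\Gamma'$ above our generator of $\F_p^\times$. It permutes the lines $\bar Fe_a$ transitively, so $\Gamma'$ is irreducible on $W$. For the same reason, the element $n^d\in T$, which commutes with $n$, is $\pm1$. It acts trivially on $V$.

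The element $n$ permutes the $d$ lines $L_c$, $c\ne0$, cyclically. Hence
\[ \theta(n)^2=\det(n\mid L_{x_0})=-\xi . \]
By \eqref{eq:xi}, and since $d$ is even, $\theta(n)$ has order $2d$. So $n$ has order $2d$, and $\Gamma'=A\rtimes\langle n\rangle$. As $A$ lies in the commutator subgroup of $\Gamma'$, it is killed by $\theta$. Putting $G_0=G_{x_0}$, we obtain
\[ G_0\cap N_G(A)=A . \]

Next, \emph{every diagonalizable subgroup $B\subset G_0$ normalized by $A$ lies in $A$}. Indeed, $A$ permutes the characters of $B$ occurring in $W$. There are fewer than $p$ of them, so it fixes each one. Hence $B$ commutes with $A$, and $B\subset T\cap G_0=A$.

The unipotent radical of $G_0^\circ$ is normalized by $\Gamma'$. Its space of fixed vectors in $W$ is nonzero and $\Gamma'$-stable, so this radical is trivial. The reductive group $G_0^\circ$ has an $A$-stable maximal torus \cite[Theorem 7.5]{St68}. That torus is trivial by the previous paragraph, so $G_0$ is finite.

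Now $A$ is its own normalizer in $G_0$, hence is a Sylow $p$-subgroup. By Burnside's theorem it has a normal complement $K$. Suppose $K\ne1$. For a prime dividing $|K|$, the number of Sylow subgroups of $K$ is prime to $p$, so one of them is $A$-stable. Its centre is nontrivial and lies in $A$, which is absurd. Thus $G_0=A$. Finally $\Gamma$ normalizes $G_0$, so $\Gamma=\Gamma'$.
\end{proof}

The orbit of $L_{x_0}$ is therefore open. As $\bar X$ has only one open orbit, it is the locus $\Delta\ne0$. Normalize $\Delta(x_0)=1$. Since $\theta(\Gamma)=\mu_{2d}$, each $X_m$ with $m\ne0$ is a single geometric $G$-orbit.

\begin{corollary}\label{cor:D}
The divisor $D=\{\Delta=0\}$ is geometrically integral. The locus $Z\subset D$ where $\Delta$ is not smooth has codimension at least $2$ in $X$.
\end{corollary}
\begin{proof}
An irreducible component of $D$ over $\bar F$ is the divisor of a homogeneous function $f$ of degree $k$, with $0<k\le2d$. The function $f$ is invariant because $G$ is connected and has no characters. So it is a nonzero constant on $X_1$. As $X_1$ is stable under $\mu_{2d}$, we get $k=2d$, and $f$ is proportional to $\Delta$. Euler's identity gives $Z\subset D$, and $Z\ne D$ because $D$ is reduced.
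\end{proof}

\subsection{Parametrization of orbits}
For a field $k\supset F$ and $m\in k^\times$, put $A_m=\mu_p\otimes\chi_m$. For $x\in X_\reg$, a \emph{complement} means a subgroup of $\Gamma_x$ that $\theta_x$ maps isomorphically onto $\mu_{2d}$.

\begin{proposition}\label{prop:param}
For one of the two choices of $L_0$, the following holds.
\begin{enumerate}
\item[(i)] For $x\in X_m(k)$, the $k$-group $G_x$ is isomorphic to $A_m$.
\item[(ii)] There is a bijection $\inv:G(k)\backslash X_m(k)\to H^1(k,A_m)$, compatible with extension of $k$.
\item[(iii)] We have $\inv(x)=0$ if and only if $\Gamma_x$ has a complement defined over $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
An element $\gamma\in\Gamma$ acts on $A$ by $j(\theta(\gamma)^{-2})$, for an isomorphism $j:\mu_d\to\F_p^\times$. Replacing $\xi$ by $\xi^{-1}$ inverts $j$, so we can arrange $j=\iota$. Write $x=tgx_0$ over $\bar k$, with $t^{2d}=m$. For a Galois automorphism $\sigma$, the element $g^{-1}\sigma(g)$ lies in $\Gamma$, and its image under $\theta$ is $t/\sigma(t)$. It thus acts on $A$ by $\iota(\sigma(t^2)/t^2)=\chi_m(\sigma)$. This proves (i).

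By Proposition \ref{prop:stab}, the group $G_x$ permutes the complements in $\Gamma_x$ simply transitively. The pairs consisting of a point $x\in X_\reg$ and a complement form an $F$-variety $\widetilde X$, finite \'etale of degree $p$ over $X_\reg$. The map $\Delta:\widetilde X\to\Gm$ is a $G$-torsor. Since $H^1(k,G)=1$, its fibre $\widetilde X_m$ has a $k$-point. This identifies $\widetilde X_m\to X_m$ with $G\to G/A_m$. Define $\inv(x)$ as the class of the fibre above $x$. Then (iii) is clear, and (ii) follows from $H^1(k,G)=1$.
\end{proof}

We make this choice of $L_0$ from now on. The identifications with $A_m$ are unique up to $\F_p^\times$, which preserves every subgroup of $H^1(k,A_m)$. Up to this ambiguity, $\inv(x)$ is unchanged when $x$ is multiplied by an element of $k^\times$.

\section{Measures and heights}\label{sec:measures}
\subsection{Orbital integrals}
We have $X=H/P'$, where $P'=\mathrm{SL}(p)\ltimes N$ and $N$ is the unipotent radical of the stabilizer $P$ of a Lagrangian. Thus $X$ has an $H$-invariant volume form $\omega_X$. It is homogeneous of degree $2d$, since $\det T\bar X=\OO(2d)$.

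Let $\omega_G$ be an invariant volume form on $G$, transported to the fibres $X_m$ by the orbit maps. The quotient of $\omega_X$ by $\mathrm d\Delta\wedge\omega_G$ is invariant under $G\times\Gm$, hence constant. We normalize it to be $1$. Decompose the Tamagawa measures on $X(\A)$, $G(\A)$ and $\A$ into local measures compatible with this relation.

For $m\in F_v^\times$ and $c\in H^1(F_v,A_m)$, choose $x\in X_m(F_v)$ with $\inv(x)=c$. The orbital integral and the stable orbital integral are
\[ J_v(m,c,\Phi)=\int_{G(F_v)}\Phi(g^{-1}x)\dd g,\qquad SJ_v(m,\Phi)=\frac1{|A_m(F_v)|}\sum_cJ_v(m,c,\Phi). \]
Thus $SJ_v(m,\Phi)$ is the integral of $\Phi$ over the fibre $X_m(F_v)$, and
\begin{equation}\label{eq:weyl}
\int_{X(F_v)}\Phi(x)\dd x=\int_{F_v}SJ_v(m,\Phi)\dd m .
\end{equation}

\subsection{The unramified case}
Fix a split maximal torus $T_H\subset H$ containing the image of $T$, and a Chevalley model of $H$ adapted to it. Then $X(\OO_v)$ is the set of primitive pure spinors in the spinor lattice. Fix a finite set of places $S_0$, containing those above $2pd\infty$, such that over $\OO_{S_0}$
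\begin{itemize}
\item the action of $G$ and the function $\Delta$ are defined, and $\omega_X$, $\omega_G$ vanish nowhere;
\item $\widetilde X$ is finite \'etale over $X_\reg$ and is a $G$-torsor over $\Gm$.
\end{itemize}
For $v\notin S_0$ we arrange $\vol\,G(\OO_v)=\vol\,\OO_v=1$. Counting points on $H/P'$ gives $\vol\,X(\OO_v)=1+O(q_v^{-2})$. Extend $Z$ as the non-smooth locus of $\Delta$ over $\OO_{S_0}$, and put
\[ \Phi_v^\circ=\text{the characteristic function of }(X\smallsetminus Z)(\OO_v). \]

\begin{proposition}\label{prop:unram}
After enlarging $S_0$, the following holds for $v\notin S_0$ and nonzero $m\in\OO_v$.
\begin{enumerate}
\item[(i)] $SJ_v(m,\Phi_v^\circ)=1$. In particular, $J_v(m,c,\Phi_v^\circ)\le p$ for all $c$.
\item[(ii)] If $v(m)<d$, then $J_v(m,c,\Phi_v^\circ)$ is $1$ for unramified $c$ and $0$ for other $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose $v(m)=0$. By Lang's theorem and Hensel's lemma, $H^1(\OO_v,G)=1$. So $X_m=G/A_m$ over $\OO_v$, with $A_m$ finite \'etale, and
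\[ G(\OO_v)\backslash X_m(\OO_v)=H^1(\OO_v,A_m)=H^1_\ur(F_v,A_m). \]
The transporter between two integral points is finite over $\OO_v$, so its $F_v$-points are integral. This gives (ii). Assertion (i) follows from $|H^1_\ur|=|H^0|$.

Suppose $v(m)>0$. Since $\Delta$ is smooth outside $Z$,
\[ SJ_v(m,\Phi_v^\circ)=\frac{|(D\smallsetminus Z)(k_v)|}{|G(k_v)|}. \]
This number does not depend on $m$. By Corollary \ref{cor:D} and the Lang--Weil estimate, it tends to $1$ as $q_v\to\infty$. If $0<v(m)<d$, then $A_m$ and $A_m^\vee$ are ramified, so $H^0(F_v,A_m)=H^1(F_v,A_m)=0$. The number above then equals $J_v(m,0,\Phi_v^\circ)$. This is the volume of a union of cosets of $G(\OO_v)$, hence an integer. It is therefore $1$ for large $q_v$.
\end{proof}

\subsection{Heights}\label{sec:heights}
The spinor lattice has a basis of $T_H$-eigenvectors $s_w$. They are pure spinors, and their Lagrangians $L_w$ are the $T_H$-fixed points of $\bar X$. Let $\|\cdot\|_v$ be the maximum norm in this basis, and put $\|\cdot\|=\prod_v\|\cdot\|_v$.

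For a Borel subgroup $B\supset T_H$ of $H$, the Bruhat cell $BL_w$ is a principal homogeneous space under a unipotent group $N_w$. This group is the product of the root groups for the $B$-positive roots occurring in $T_{L_w}\bar X$. At a finite place, the Gindikin--Karpelevich formula \cite{Lan71} reads
\begin{equation}\label{eq:GK}
\int_{N_w(F_v)}\|ns_w\|_v^{-s}\dd n=\prod_{\alpha\in I_w}\frac{1-q_v^{|\alpha|-1-s}}{1-q_v^{|\alpha|-s}},\qquad \vol\,N_w(\OO_v)=1 .
\end{equation}
Here $I_w$ is the lower ideal attached to the cell in the poset of roots of $N$, and $|\alpha|$ is the height of the root $\alpha$. The archimedean integrals converge for $s>\max_{I_w}|\alpha|$. The highest root has height $2d-1$, and it belongs to $I_w$ only for the open cell.

Let $\mathcal M$ be the space of alternating $p\times p$ matrices, and put $\Lambda=\mathcal M(\OO)$. The open subset of $\bar X$ where a given coordinate is nonzero is isomorphic to $\mathcal M$. Up to sign, the coordinates of the point $u\in\mathcal M$ are its principal Pfaffians $\mathrm{Pf}_I(u)$, with $\mathrm{Pf}_\emptyset=1$. Put
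\[ h(u)=\prod_{v<\infty}\max_I|\mathrm{Pf}_I(u)|_v . \]
This is a function on $\mathcal M(F)/\Lambda=\bigoplus_{v<\infty}\mathcal M(F_v)/\mathcal M(\OO_v)$. Let $r(u)$ be the order of $u$ in this group. Then $r(u)$ divides $h(u)$. Let $\varphi$ be Euler's function.

\begin{lemma}\label{lem:height}
For all $Y>0$ we have
\begin{enumerate}
\item[(i)] $\displaystyle\sum_{u\bmod\Lambda,\ h(u)\le Y}\frac{r(u)}{\varphi(r(u))}\ll Y^{2d}$;
\item[(ii)] $\vol\{n\in N_w(\A):\|ns_w\|\le Y\}\ll_s Y^s$, where $s=2d$ for the open cell, and any $s>2d-1$ is allowed for the other cells.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z=q_v^{2d-1-s}$. For the open cell, \eqref{eq:GK} is $(1-z)^{-1}$ times a power series in $z$ whose coefficients have absolute sum $1+O(q_v^{-1})$. Hence
\begin{equation}\label{eq:localcount}
\#\bigl\{u\in\mathcal M(F_v)/\mathcal M(\OO_v):\max_I|\mathrm{Pf}_I(u)|_v=q_v^k\bigr\}\le q_v^{(2d-1)k}\bigl(1+O(q_v^{-1})\bigr).
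\end{equation}
For a constant $C$, the sum in (i) is then bounded by the following sum over ideals:
\[ Y^{2d-1}\sum_{\mathrm N\mathfrak a\le Y}\ \prod_{\fp\mid\mathfrak a}\Bigl(1+\frac C{\ell_\fp}\Bigr)\ll Y^{2d}\prod_\fp\Bigl(1+\frac C{\ell_\fp q_\fp}\Bigr)\ll Y^{2d}. \]
For the open cell, (ii) follows from (i) and the convergence of the archimedean integrals at $s=2d$. For the other cells, the integral of $\|ns_w\|^{-s}$ over $N_w(\A)$ converges for $s>2d-1$, by \eqref{eq:GK}. This gives (ii).
\end{proof}

\section{Counting on the cone: the statements}\label{sec:statements}
\subsection{Elliptic points and test functions}
\begin{definition}
A point $x\in X(F)$ is \emph{elliptic} if $\Delta(x)\ne0$ and $\inv(x)\ne0$. For a function $\Phi$ on $X(\A)$, put $\Phi_t(x)=\Phi(t^{-1}x)$ and
\[ K_\el(g,\Phi)=\sum_{x\text{ elliptic}}\Phi(g^{-1}x),\qquad T_\el(\Phi)=\int_{[G]}K_\el(g,\Phi)\dd g . \]
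A \emph{test function} is a function $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi_v^\circ$, where $S\supset S_0$ is finite and $\Phi_S\geq0$ is a Riemann function on $X(F_S)$.
\end{definition}

\subsection{Three counting theorems}
\begin{theorem}\label{thm:equi}
For every Riemann function $\Phi$ on $X(\A)$,
\[ \lim_{t\to\infty}|t|^{-2d}\sum_{x\in X(F)}\Phi_t(x)=\int_{X(\A)}\Phi(x)\dd x . \]
\end{theorem}

\begin{theorem}\label{thm:cusp}
Let $\Phi\geq0$ be a bounded measurable function of compact support on $X(\A)$. There are $C,\eta>0$ such that for $t\geq1$,
\[ \int_{[G]}\max\bigl(K_\el(g,\Phi_t)-C|t|^{2d},\,0\bigr)\dd g\ll|t|^{2d-\eta}. \]
\end{theorem}

\begin{theorem}\label{thm:sieve}
Let $S\supset S_0$ be finite and let $\Omega\subset X(F_S)$ be compact. Let $\mathcal N(t,R)$ be the number of $x\in X(\OO_S)\cap t\Omega$ that reduce into $Z$ at some prime $\fp\notin S$ with $\ell_\fp>R$. Then
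\[ \lim_{R\to\infty}\limsup_{t\to\infty}|t|^{-2d}\mathcal N(t,R)=0 . \]
\end{theorem}

\section{Stabilization of the elliptic terms}\label{sec:stab}
\subsection{Pre-stabilization}
Let $\Phi$ be a test function. Write $J(m,c,\Phi)$ and $SJ(m,\Phi)$ for its adelic orbital integrals and stable orbital integrals. By Proposition \ref{prop:param}, unfolding gives
\begin{equation}\label{eq:unfold}
T_\el(\Phi)=\sum_{m\in F^\times}\frac1{|A_m(F)|}\sum_{0\ne c\in H^1(F,A_m)}J(m,c,\Phi).
\end{equation}
The stable counterpart of this distribution is
\[ ST(\Phi)=\sum_{m\in F^\times}SJ(m,\Phi). \]

\begin{remark}
Restore the term $c=0$ in \eqref{eq:unfold}. Poitou--Tate duality and Poisson summation then rewrite the term indexed by $m$ as
\[ |A_m^\vee(F)|^{-1}\sum_{\kappa\in H^1(F,A_m^\vee)}J^\kappa(m,\Phi). \]
Here $J^\kappa$ is the Fourier transform of $c\mapsto J(m,c,\Phi)$, and $J^0=SJ$. This is the analogue of the pre-stabilization in \cite[\S5.1]{Li15}. We shall not need it, since we evaluate $T_\el$ directly.
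\end{remark}

\subsection{The asymptotic formula}
\begin{theorem}\label{thm:main}
For every test function $\Phi$,
\[ \lim_{t\to\infty}|t|^{-2d}\,T_\el(\Phi_t)=\int_{X(\A)}\Phi(x)\dd x . \]
If $\Phi_S\in C_c(X_\reg(F_S))$, then $T_\el(\Phi_t)=ST(\Phi_t)+o(|t|^{2d})$.
\end{theorem}
\begin{proof}
Replace $\Phi_v^\circ$ by the characteristic function of $X(\OO_v)$ for all $v\notin S$ with $\ell_v>R$. The result is a Riemann function whose integral tends to that of $\Phi$ as $R\to\infty$. By Theorem \ref{thm:sieve}, the conclusion of Theorem \ref{thm:equi} therefore holds for $\Phi$.

We claim that the non-elliptic points contribute $o(|t|^{2d})$ to that count. For $v\notin S$, consider the open compact set
\[ E_v=\{x\in X(\OO_v):v(\Delta(x))=0,\ \inv(x)\ne0\}. \]
The group $A_m(F_v)$ is nontrivial for a proportion $1/d$ of the units $m$. So $\vol\,E_v=(1-q_v^{-1})/p$, by Proposition \ref{prop:unram} and \eqref{eq:weyl}. A non-elliptic rational point lies in no $E_v$. Imposing this condition at sufficiently many places gives a set of arbitrarily small measure. The claim follows from Theorem \ref{thm:equi}.

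The translates of $\Phi$ by $G(\A)$ are again test functions. Hence $|t|^{-2d}K_\el(g,\Phi_t)\to\int\Phi$ for every $g$. Take $C>\int\Phi$ in Theorem \ref{thm:cusp}, and apply dominated convergence to $\min(|t|^{-2d}K_\el(g,\Phi_t),C)$. Since $\vol[G]=1$, we obtain the first assertion.

By Proposition \ref{prop:unram}(i), $ST(\Phi_t)$ is the sum of $SJ(t^{-2d}m,\Phi_S)$ over the nonzero $m\in\OO_S$. The lattice $\OO_S$ has covolume $1$ in $F_S$. Thus $|t|^{-2d}ST(\Phi_t)$ is a Riemann sum for the integral \eqref{eq:weyl}. This gives the second assertion.
\end{proof}

\subsection{Application to Selmer groups}
Let $M$ be a Galois module of order $p$ over $F$. Let $S$ be a finite set of places containing the archimedean ones. For each $v\in S$, fix a class $m_v\in F_v^\times/F_v^{\times d}$ and a subgroup $\mathcal L_v\subset H^1(F_v,M\otimes\chi_{m_v})$.

Let $\mathcal F(B)$ be the set of classes $m\in F^\times/F^{\times d}$ of height at most $B$ that localize to the $m_v$. For such $m$, let $\Sel(m)\subset H^1(F,M\otimes\chi_m)$ consist of the classes that lie in $\mathcal L_v$ for $v\in S$ and are unramified outside $S$.

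\begin{theorem}\label{thm:selmer}
We have
\[ \lim_{B\to\infty}\frac1{|\mathcal F(B)|}\sum_{m\in\mathcal F(B)}|\Sel(m)|=1+c(\mathcal L),\qquad c(\mathcal L)=\prod_{v\in S}\frac{|\mathcal L_v|}{|H^0(F_v,M\otimes\chi_{m_v})|}. \]
\end{theorem}
\begin{proof}
\emph{Reductions.} Adding a place to $S$, with the unramified condition, splits the family into finitely many families with the same constant $c(\mathcal L)$. So we may assume that $S\supset S_0$, that $\OO_S$ is principal, and that $M=\mu_p\otimes\chi_{m_0}$ for an $S$-unit $m_0$. Omitting the places of $S$ from the height changes it by a constant factor on the family. We use this modified height. Replacing $m$ by $m_0m$, we may then assume $M=\mu_p$.

Let $\mathcal C\subset F_S^\times$ be the coset of $F_S^{\times d}$ given by the $m_v$. Call $m\in\OO_S\cap\mathcal C$ \emph{reduced} if $v(m)<d$ for all $v\notin S$. Each class in the family has a reduced representative $m$, unique up to $\OO_S^{\times d}$, and its height is $|m|_S$. By the unit theorem, $\OO_S^{\times d}$ has a relatively compact fundamental domain $\Omega$, with negligible boundary, in $\{m\in\mathcal C:\frac12<|m|_S\le1\}$. Define $t$ by $|t|^{2d}=B$. The classes of height in $(B/2,B]$ correspond to the reduced elements of $t^{2d}\Omega$. By the usual sieve for power-free integers, their number is asymptotic to
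\begin{equation}\label{eq:number}
B\,\vol(\Omega)\prod_{v\notin S}(1-q_v^{-d}).
\end{equation}

\emph{The test function.} The group $G(F_S)$ acts properly on $X_\reg(F_S)$. The group $G(F_S)\times F_S^\times$ has finitely many orbits there, all open. We can therefore choose $\phi\geq0$ in $C_c(X_\reg(F_S))$ whose orbital integrals are positive above the closure of $\Omega$. Define
\[ \Phi_S(x)=\frac{\phi(x)}{\int_{G(F_S)}\phi(g^{-1}x)\dd g} \]
if $\Delta(x)\in\Omega$ and $\inv(x_v)\in\mathcal L_v$ for all $v\in S$, and $\Phi_S(x)=0$ otherwise. This is a Riemann function. Its orbital integrals are $1$ on the orbits just specified and $0$ on the others. By \eqref{eq:weyl}, its integral is $c(\mathcal L)\vol(\Omega)$.

Let $\Phi^R$ be obtained from $\Phi_S\otimes\bigotimes_{v\notin S}\Phi_v^\circ$ by imposing $v(\Delta(x))<d$ at all $v\notin S$ with $q_v\le R$. Theorem \ref{thm:main} and Proposition \ref{prop:unram}(i) give
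\begin{equation}\label{eq:asym}
T_\el(\Phi_t^R)\sim B\,c(\mathcal L)\vol(\Omega)\prod_{v\notin S,\ q_v\le R}(1-q_v^{-d}).
\end{equation}

\emph{Comparison.} Let $B>2$, and expand the left side of \eqref{eq:asym} by \eqref{eq:unfold}. Only elements $m\in\OO_S\cap t^{2d}\Omega$ contribute. If $m$ is reduced, then $A_m$ is ramified at some place outside $S$, so $A_m(F)=0$. By Proposition \ref{prop:unram}(ii), such an $m$ contributes exactly $|\Sel(m)|-1$. All terms are nonnegative. A dyadic summation thus gives
\begin{equation}\label{eq:upper}
\sum_{m\in\mathcal F(B)}|\Sel(m)|\ll B\qquad\text{for all }B>0 .
\end{equation}

Any other contributing element has the form $m=b^dm'$. Here $m'$ is reduced, and $\mathfrak b=b\OO_S$ is a proper ideal whose prime factors have norm greater than $R$. Let $\omega(\mathfrak b)$ be the number of these primes. At each of them the local orbital integral is at most $p$, and the unramified subgroup has index at most $p$. So $m$ contributes at most $p^{2\omega(\mathfrak b)}|\Sel(m')|$. The ideal $\mathfrak b$ and the class of $m'$ determine $m\in t^{2d}\Omega$. By \eqref{eq:upper}, the total contribution of these elements is
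\[ \ll B\sum_{\mathrm N\mathfrak b>R}p^{2\omega(\mathfrak b)}\,\mathrm N\mathfrak b^{-d}, \]
with a constant independent of $R$. This sum tends to $0$ as $R\to\infty$.

Comparing \eqref{eq:number} with \eqref{eq:asym}, we see that the mean of $|\Sel(m)|-1$ over heights in $(B/2,B]$ tends to $c(\mathcal L)$. Summing over dyadic ranges completes the proof.
\end{proof}

\begin{remark}\label{rem:sub}
Suppose a subfamily is defined by local conditions at infinitely many places. Keeping only finitely many of them gives an upper bound for its sum of $|\Sel(m)|$. The classes with $[v(m)]\le1$ for all $v\notin S$ have positive density, equal to the product of the local densities. Hence their upper mean is at most $1+c(\mathcal L)$.

The classes with $[v(m)]\ne1$ for all $v$ have local densities $1-q_v^{-1}+O(q_v^{-2})$, whose product is $0$. They therefore contribute $o(B)$ to the sum of $|\Sel(m)|$. They include all $m$ with $[F(m^{1/d}):F]<d$.
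\end{remark}

\subsection{Class groups and elliptic curves}
Suppose $K_m=F(m^{1/d})$ has degree $d$. Write $\Cl(K_m)[p]_{\chi_m}$ for the subgroup of $\Cl(K_m)[p]$ on which $\mathrm{Gal}(K_m/F)$ acts by $\chi_m$. The two choices of $\iota$ give the two faithful characters of this Galois group.

\begin{corollary}\label{cor:class}
Order by height the classes $m$ with $[K_m:F]=d$. Then the mean of $|\Cl(K_m)[p]_{\chi_m}|$ is $1+p^{-[F:\Q]/2}$. The same holds if $m$ is prescribed at finitely many places.
\end{corollary}
\begin{proof}
Take $M=\Z/p$, with the unramified condition at every finite place. Each complex place contributes $1/p$ to $c(\mathcal L)$, and each finite place contributes $1$. Since $p\nmid d$, restriction to $K_m$ and class field theory identify $\Sel(m)$ with
\[ \mathrm{Hom}_{\mathrm{Gal}(K_m/F)}\bigl(\Cl(K_m),\,\Z/p\otimes\chi_m\bigr). \]
This group has the same order as $\Cl(K_m)[p]_{\chi_m}$. Now apply Theorem \ref{thm:selmer} and Remark \ref{rem:sub}.
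\end{proof}

In particular, this eigenspace vanishes for a set of $m$ of lower density at least $19/20$ when $p=5$, and at least $41/42$ when $p=7$.

\begin{corollary}\label{cor:curves}
Let $E_m$ be the curve $y^2=x^3+mx$ if $p=5$, and $y^2=x^3+m$ if $p=7$. Let $\pi\in\Z[\mu_d]$ have norm $p$. Order the classes $m\in F^\times/F^{\times d}$ by height. Then $\Sel_\pi(E_m/F)$ has mean order $2$, and $E_m(F)$ is finite for a set of $m$ of lower density at least $1-1/d$.
\end{corollary}
\begin{proof}
The curve $E_m$ is a Kummer twist of $E_1$, and $\mu_d$ maps isomorphically onto $(\Z[\mu_d]/\pi)^\times$. So $E_m[\pi]=E_1[\pi]\otimes\chi_m$ for a suitable $\iota$.

Let $S$ consist of the places above $6p\infty$, and let $\mathcal L_v$ be the image of $E_m(F_v)/\pi E_m(F_v)$. At $v\notin S$, either $E_m$ has good reduction, or $\chi_m$ is ramified and $H^1(F_v,E_m[\pi])=0$. In both cases $\mathcal L_v$ is the unramified subgroup. Thus $\Sel(m)=\Sel_\pi(E_m/F)$.

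The endomorphism $\pi$ multiplies an invariant differential by $\pi$. Comparing volumes on the compact group $E_m(F_v)$ gives $|\mathcal L_v|/|E_m(F_v)[\pi]|=|\pi|_v^{-1}$. Hence $c(\mathcal L)=1$ by the product formula, for each choice of the $m_v$. This proves the first assertion.

If $E_m(F)$ is infinite, then $|\Sel_\pi(E_m/F)|-1\geq d$. The second assertion follows.
\end{proof}

\section{Equidistribution}\label{sec:equi}
\subsection{Expanding horospheres}
Theorem \ref{thm:equi} is a form of the count of rational points on flag varieties \cite{FMT}. We derive it from mixing.

Let $x^+\in X(F)$ have stabilizer $P'=\mathrm{SL}(p)\ltimes N$. Let $a_t\in H(F_\infty)$ be the real one-parameter subgroup of the centre of the Levi factor of $P$ with $a_t^{-1}x^+=tx^+$. Then $N(F_\infty)$ is the horospherical subgroup expanded by $n\mapsto a_t^{-1}na_t$.

For an open compact subgroup $K\subset H(\A_f)$, strong approximation identifies $[H]/K$ with the quotient of the connected group $H(F_\infty)$ by an irreducible lattice. The flow $a_t$ on this quotient is mixing, by the Howe--Moore theorem. Hence the translates of a compact $N(F_\infty)$-orbit equidistribute \cite[Proposition 2.2.1]{KM96}. That is, for $\psi\in C_c([H]/K)$ and $h\in H(\A)$,
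\[ \lim_{t\to\infty}\int_{[N]}\psi(na_th)\dd n=\int_{[H]}\psi . \]
Since $a_t$ commutes with $\mathrm{SL}(p)$, dominated convergence allows us to replace $[N]$ by $[P']$.

\subsection{Proof of the count}
\begin{proof}[Proof of Theorem \ref{thm:equi}]
By approximation from above and below, we may assume that $\Phi\geq0$ is continuous. Put
\[ \Theta_t(h,\Phi)=|t|^{-2d}\sum_{x\in X(F)}\Phi_t(h^{-1}x). \]
The group $P'$ is connected and has trivial Galois cohomology. So $h\mapsto h^{-1}x^+$ identifies $P'(F)\backslash H(F)$ with $X(F)$, and likewise over $\A$. Unfolding, and then substituting $a_th$ for $h$, gives
\[ \int_{[H]}\Theta_t(h,\Phi)\psi(h)\dd h=\int_{P'(\A)\backslash H(\A)}\Phi(h^{-1}x^+)\int_{[P']}\psi(ya_th)\dd y\dd h . \]
This tends to $\int\Phi\cdot\int\psi$.

Given $\varepsilon>0$, choose nonnegative $\Phi^\pm\in C_c(X(\A))$ and a neighbourhood $\mathcal U$ of $1$ in $H(\A)$ such that
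\[ \Phi^-(h^{-1}x)\le\Phi(x)\le\Phi^+(h^{-1}x)\quad(h\in\mathcal U),\qquad\int(\Phi^+-\Phi^-)<\varepsilon . \]
Take $\psi\geq0$ of integral $1$, supported in the image of $\mathcal U$. Then $\Theta_t(1,\Phi)$ lies between the two integrals $\int\Theta_t(h,\Phi^\pm)\psi(h)\dd h$. The theorem follows.
\end{proof}

\section{The cusp}\label{sec:cusp}
\subsection{An inequality of weights}
Let $\lambda$ be a nontrivial cocharacter of $G$. Let $P_G\subset G$ and $P_H\subset H$ be the parabolic subgroups on whose Lie algebras $\lambda$ has nonnegative weights. By the Bruhat decomposition, any $L\in\bar X$ can be written as $uL'$, where $u$ is in the unipotent radical of $P_H$ and $L'=\lim_{z\to0}\lambda(z)L$ is fixed by $\lambda$.

Let $\nu(L,\lambda)$ be the sum of the absolute values of the negative weights of $\lambda$ on $T_{L'}\bar X$. Let $\nu_G(\lambda)$ be the same sum for $\mathfrak g$.

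\begin{proposition}\label{prop:weights}
If $x\in X(F)$ is elliptic and $\lambda$ is defined over $F$, then $\nu(L_x,\lambda)<\nu_G(\lambda)$.
\end{proposition}
\begin{proof}
Put $L=L_x$ and $\mathcal T=T_L\bar X$. Let $\mathfrak g^{\geq j}$ and $\mathfrak h^{\geq j}$ be the sums of the weight spaces of weight at least $j$. Let $\mathcal T^{\geq j}$ be the image of $\mathfrak h^{\geq j}$ in $\mathcal T$. The element $u$ preserves the filtration of $\mathfrak h$ and acts trivially on its graded pieces. It therefore identifies $\operatorname{gr}\mathcal T$ with $T_{L'}\bar X$, and the graded infinitesimal action at $L$ with the infinitesimal action at $L'$.

Since $\Delta(x)\ne0$, the map $\mathfrak g\to\mathcal T$ is bijective. It induces surjections
\begin{equation}\label{eq:surj}
\mathfrak g/\mathfrak g^{\geq j}\longrightarrow\mathcal T/\mathcal T^{\geq j}.
\end{equation}
Summing dimensions over $j\le0$ gives $\nu(L,\lambda)\le\nu_G(\lambda)$.

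Suppose equality holds. Then \eqref{eq:surj} is bijective for all $j\le0$. Let $C=P_HL$; this is a smooth irreducible variety containing $L'$. The case $j=0$ gives $\dim C=\dim P_G$. Passing to graded pieces shows that $\mathfrak g$ maps onto $T_{L'}\bar X/T_{L'}C$. Hence the action map $G\times C\to\bar X$ is smooth at $(1,L')$.

Let $\bar D\subset\bar X$ be the divisor of $\Delta$. It contains $L'$, because $L'$ has an infinite stabilizer. It is reduced, by Corollary \ref{cor:D}. Its pullback $G\times(\bar D\cap C)$ is thus reduced near $(1,L')$. So $\Delta$ vanishes to order exactly one along some prime divisor of $C$.

Now work over $\bar F$, and consider
\[ C_1=\{y\in X_1:L_y\in C\}. \]
This is the \'etale cover of $C\smallsetminus\bar D$ obtained by extracting a $2d$-th root of $\Delta$. It is irreducible, by Eisenstein's criterion at the prime divisor just found. The group $P_G$ acts on $C_1$ with finite stabilizers, and has the same dimension. It therefore acts transitively. In particular
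\[ \theta_x(\Gamma_x\cap P_G)=\mu_{2d}. \]

As $\ker\theta_x$ has prime order, $\Gamma_x\cap P_G$ is either $\Gamma_x$ or a complement. It is not $\Gamma_x$, because $\Gamma_x$ is irreducible on $W$ and $P_G$ is a proper parabolic subgroup. So it is a complement, and it is defined over $F$. By Proposition \ref{prop:param}(iii), $\inv(x)=0$. This contradicts ellipticity.
\end{proof}

\subsection{Proof of the estimate}
\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Let $\mathfrak a^+\subset X_*(T)\otimes\mathbb R$ be a closed Weyl chamber of $G$, and let $2\rho$ be the sum of the positive roots. For $\lambda\in\mathfrak a^+$, let $a_\lambda\in T(F_\infty)$ be the diagonally embedded positive element with $|\chi(a_\lambda)|=e^{\chi(\lambda)}$ for all characters $\chi$. Reduction theory gives a compact set $\mathcal K\subset G(\A)$ such that, for $f\geq0$,
\begin{equation}\label{eq:siegel}
\int_{[G]}f(g)\dd g\ll\int_{\mathfrak a^+}\sup_{k\in\mathcal K}f(a_\lambda k)\,e^{-2\rho(\lambda)}\dd\lambda .
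\end{equation}
The closed Weyl chambers of $H$ cut $\mathfrak a^+$ into finitely many rational polyhedral cones. Fix one such cone $\mathfrak c$ and the corresponding Borel subgroup $B\supset T_H$. Let $\lambda\in\mathfrak c$ and $k\in\mathcal K$. We split $K_\el(a_\lambda k,\Phi_t)$ into sums $K_w$, according to the cell $N_wL_w$ containing $L_x$.

If $x$ contributes, then $t^{-1}a_\lambda^{-1}x$ lies in a fixed compact subset of $X(\A)$. Hence $\|a_\lambda^{-1}x\|\ll|t|$, and only boundedly many contributing $x$ have the same Lagrangian. For a constant $C_1$, this gives
\[ K_w\ll\#\{n\in N_w(F):\|a_\lambda^{-1}ns_w\|\le C_1|t|\}. \]
Let $\mathcal D$ be a relatively compact fundamental domain for $N_w(\A)/N_w(F)$. Since $\lambda$ is $B$-dominant, $a_\lambda^{-1}\mathcal Da_\lambda$ stays in a fixed compact set. So, for a constant $C_2$,
\[ K_w\ll\vol\{n\in N_w(\A):\|a_\lambda^{-1}ns_w\|\le C_2|t|\}. \]

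Let $\mu_w$ be the weight of $s_w$. The sum of the roots occurring in $T_{L_w}\bar X$ is $-2d\mu_w$. Let $-\nu_w$ be the sum of those that are $B$-negative. The sum of the roots of $N_w$ is then $\nu_w-2d\mu_w$. Conjugating by $a_\lambda$ and applying Lemma \ref{lem:height}(ii), we obtain
\begin{equation}\label{eq:cell}
K_w\ll|t|^s\exp\bigl(\nu_w(\lambda)+(s-2d)\mu_w(\lambda)\bigr).
\end{equation}

For the open cell, $\nu_w=0$ and $s=2d$. Thus $K_w\le C|t|^{2d}$ for a constant $C$.

Consider any other cell. We may assume that it contains $L_x$ for some elliptic $x$, since otherwise $K_w=0$. For every nonzero integral $\lambda\in\mathfrak c$, Proposition \ref{prop:weights} gives
\[ \nu_w(\lambda)=\nu(L_x,\lambda)<\nu_G(\lambda)=2\rho(\lambda). \]
The first equality holds because $\lim_{z\to0}\lambda(z)L_x$ is conjugate to $L_w$ under the centralizer of $\lambda$. The cone $\mathfrak c$ has finitely many integral generators, so $2\rho(\lambda)-\nu_w(\lambda)\gg\|\lambda\|$ on $\mathfrak c$. Take $s=2d-\eta$ in \eqref{eq:cell}, with $\eta>0$ small. Then the integral of $\sup_kK_w$ against $e^{-2\rho(\lambda)}\dd\lambda$ over $\mathfrak c$ is $O(|t|^{2d-\eta})$. The theorem now follows from \eqref{eq:siegel}.
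\end{proof}

\section{The sieve}\label{sec:sieve}
\subsection{Lattices in the open cell}
We use the notation of \S\ref{sec:heights}, and put $n=\operatorname{rank}_\Z\Lambda$. We shall cover most points $u\in\mathcal M(F)$ by the lattices $\Lambda+\Z u$, and sieve inside each lattice. The first lemma will show that these lattices are rarely skew.

\begin{lemma}\label{lem:skew}
There is a constant $C$ such that, for nonzero $\alpha\in\mathrm{Hom}(\Lambda,\Z)$,
\[ \#\{u\bmod\Lambda:h(u)\le Y,\ \alpha(u)\in\Z\}\ll(1+|\alpha|)^CY^{2d-1/4}. \]
\end{lemma}
\begin{proof}
The condition $\alpha(u)\in\Z$ can be checked on the primary components of $u$. So the sum of $h(u)^{-s}$ over these $u$ is a product of factors $\mathcal E_\ell$ over rational primes. Take $s=2d-1/4$. By \eqref{eq:localcount}, the $\mathcal E_\ell$ are uniformly bounded, and the terms with $h(u)\geq\ell^2$ contribute $O(\ell^{-3/2})$.

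If $h(u)=\ell$, then $u$ is a matrix of rank two in $\fp^{-1}\Lambda/\Lambda\simeq\mathcal M(\F_\ell)$, for a prime $\fp$ of norm $\ell$. The matrices of rank two form a geometrically irreducible variety of dimension $2d-1$, which spans $\mathcal M$. The form $\alpha$ induces a nonzero linear form on $\fp^{-1}\Lambda/\Lambda$, except for $O(\log(2+|\alpha|))$ primes $\fp$. Away from these primes there are $O(\ell^{2d-2})$ terms with $h(u)=\ell$, so $\mathcal E_\ell=1+O(\ell^{-3/2})$.

Hence $\prod_\ell\mathcal E_\ell\ll(1+|\alpha|)^C$. The count in the lemma is at most $Y^s\prod_\ell\mathcal E_\ell$.
\end{proof}

Let $f_1,f_2\in\OO[\mathcal M]$ be nonconstant polynomials that are coprime over $F$. Say that $u\in\mathcal M(F)$ is \emph{bad at $\fp$} if it is $\fp$-integral and $f_1(u)\equiv f_2(u)\equiv0\pmod\fp$.

\begin{proposition}\label{prop:affine}
Let $\mathcal B\subset\mathcal M(F_\infty)$ be bounded, and let $R$ be large. The number of $u\in\mathcal M(F)\cap\mathcal B$ with $h(u)\le Y$ that are bad at some $\fp$ with $\ell_\fp>R$ is $O(Y^{2d}/R)+o(Y^{2d})$.
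\end{proposition}
\begin{proof}
Put $U=\lfloor Y^\delta\rfloor$, with $\delta>0$ small. By Lemma \ref{lem:skew}, only $o(Y^{2d})$ of the points $u$ satisfy $\alpha(u)\in\Z$ for some $\alpha$ with $0<|\alpha|\le U$. We discard them.

Group the remaining points by the lattice $\Lambda'=\Lambda+\Z u$, and put $r=[\Lambda':\Lambda]\le Y$. Since $h(ku)\le h(u)$ for $k\in\Z$, the $\varphi(r)$ generators of $\Lambda'/\Lambda$ all have the same value of $h$. Lemma \ref{lem:height}(i) therefore gives
\begin{equation}\label{eq:sumr}
\sum_{\Lambda'}r\ll Y^{2d}.
\end{equation}

Fix $\Lambda'$. Let $\mathcal P$ be the set of primes $\fp$ with $\ell_\fp>R$ at which $\Lambda'$ is integral. A generator is $\fp$-integral exactly when $\Lambda'$ is, so only primes of $\mathcal P$ matter. The dual lattice of $\Lambda'$ has no nonzero vector of length at most $U$. By the transference theorem for successive minima, $\Lambda'$ has a basis $b_1,\dots,b_n$ with $|b_i|\ll1/U$. After a bounded unimodular change of basis, we may assume that the top-degree part of $f_1$ takes a nonzero value $\beta$ at $b_1$.

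We claim the following, uniformly in $\Lambda'$ and in $u_0\in\Lambda'$ lying in a fixed bounded set. The proportion of integer vectors $k\in[1,U]^n$ for which $u_0+\sum k_ib_i$ is bad at a prime of $\mathcal P$ is
\begin{equation}\label{eq:prop}
O\bigl(1/R+(\log Y)/U\bigr).
\end{equation}
A fixed bounded set contains $O(r)$ points of $\Lambda'$. Averaging over $u_0$, the claim bounds the number of bad points of $\Lambda'\cap\mathcal B$ by $r$ times \eqref{eq:prop}. Together with \eqref{eq:sumr}, this proves the proposition.

To prove the claim, put $g_j(k)=f_j(u_0+\sum k_ib_i)$. The affine map $k\mapsto u_0+\sum k_ib_i$ onto $\mathcal M$ is surjective over $F$. It remains surjective modulo each $\fp\in\mathcal P$, because $\Lambda'\supset\Lambda$. So $g_1$ and $g_2$ are coprime over $F$. As $R$ is large, they are also nonzero and coprime modulo each $\fp\in\mathcal P$. Their coefficients are bounded at the archimedean places, and become integral after multiplication by a bounded power of $r$.

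If $\ell=\ell_\fp\le U$, the two polynomials have $O(\ell^{n-2})$ common zeros in $\F_\ell^n$. These primes contribute a proportion $O(\sum_{\ell>R}\ell^{-2})=O(1/R)$.

Now consider the primes with $\ell_\fp>U$. The resultant $\varrho(k_2,\dots,k_n)$ of $g_1$ and $g_2$ with respect to $k_1$ is a nonzero polynomial of bounded degree. There are three cases.
\begin{itemize}
\item The vectors with $\varrho(k_2,\dots,k_n)=0$ have proportion $O(1/U)$.
\item Only $O(\log Y)$ primes of $\mathcal P$ divide $\beta$. Modulo each of them, $g_1$ vanishes on a proportion $O(1/U)$ of the vectors.
\item Fix $k_2,\dots,k_n$ with $\varrho\ne0$. A bad prime divides this value of $\varrho$. After multiplication by a bounded power of $r$, that value is a nonzero integer of $F$ with norm $Y^{O(1)}$. So there are $O(\log Y)$ such primes. For each one that does not divide $\beta$, at most $\deg f_1$ values of $k_1$ are bad.
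\end{itemize}
This establishes \eqref{eq:prop}.
\end{proof}

\subsection{Proof of the sieve estimate}
\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Fix $\varepsilon>0$. First consider the points $x\in X(\OO_S)\cap t\Omega$ for which some coordinate of $t^{-1}x$ has absolute value at most $\varepsilon$ at some archimedean place. By Theorem \ref{thm:equi}, their number is at most $(c_\varepsilon+o(1))|t|^{2d}$, where $c_\varepsilon\to0$ as $\varepsilon\to0$.

Any other point $x$ has, in each coordinate chart of \S\ref{sec:heights}, a parameter $u$ in a bounded set $\mathcal B_\varepsilon$. Moreover $h(u)\le\|x\|\ll|t|$, and the map $x\mapsto u$ has bounded fibres. By Corollary \ref{cor:D}, the image of $Z$ in each chart is contained in the zero set of two coprime polynomials. The same is true modulo all sufficiently large primes.

Suppose $x$ reduces into $Z$ at such a prime $\fp$. Since $x$ is primitive, one of its coordinates is a unit at $\fp$. In the corresponding chart, $u$ is bad at $\fp$. Applying Proposition \ref{prop:affine} in each chart gives
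\[ \limsup_{t\to\infty}|t|^{-2d}\mathcal N(t,R)\le c_\varepsilon+O_\varepsilon(1/R). \]
Let $R\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\end{document}
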